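\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\EE}{\mathcal E}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ka}{\kappa}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Bubble towers for the energy-critical NLS]{Bubble towers for the energy-critical NLS equation in dimension three and above}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the focusing energy-critical nonlinear Schr\"odinger equation (NLS)
\[
i\partial_tu+\Delta u+|u|^{\frac4{d-2}}u=0,\qquad x\in\R^d .
\]
For every $d\geq3$ and $J\geq2$ we construct a solution which is asymptotic in $H^1$, as $t\to+\infty$, to a sum of $J$ concentric stationary states, $J-1$ of which concentrate at distinct explicit rates. The stationary states are vortex rings of large winding number. In dimensions three, four and five the existence of such a solution is new already for $J=2$.
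\end{abstract}

\maketitle

\section{Introduction}

In this paper we construct solutions of the focusing energy-critical NLS which split, for large times, into any prescribed number of stationary states with a common centre and separated scales.

We consider, for $d\geq3$, the equation
\begin{equation}\label{nls}
i\partial_tu+\Delta u+f(u)=0,\qquad f(u)=|u|^{p-1}u,\qquad p=\frac{d+2}{d-2}.
\end{equation}
Its flow conserves the $L^2$ norm and the energy
\[
E(u)=\frac12\int|\nabla u|^2-\int F(u),\qquad F(u)=\frac{|u|^{p+1}}{p+1}.
\]
The energy is invariant under the scaling $u_\la(x)=\la^{-\frac{d-2}2}u(x/\la)$. If $Q$ is a nonzero finite energy solution of $\Delta Q+f(Q)=0$, the functions $e^{i\theta}Q_\la$ are called \emph{bubbles}. The soliton resolution conjecture predicts that solutions bounded in the energy space decouple into bubbles and radiation, and one would like to know which configurations occur. We call \emph{bubble tower of height $J$} a solution asymptotic to $\sum_{j=1}^Je^{i\theta_j}Q_{\la_j(t)}$, with $\la_j/\la_{j-1}\to0$ and no radiation.

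Most of the literature concerns the radial ground state $W$, which determines the scattering threshold \cite{KM,DM}. In dimension three, solutions with one concentrating bubble were constructed in infinite time in \cite{OP} and in finite time in \cite{Sch,Kim}; see also \cite{Shape} for solutions with an oscillating profile. Towers of height two were obtained by Jendrej \cite{J} for $d\geq7$, and recently by Jendrej, Li and Xu \cite{JLX} for $d=6$. We know of no such result for $d\leq5$. The existence of concentric configurations with two or more concentrating bubbles is recorded as open, for all $d\geq3$, in the introduction of \cite{Kim}. Such configurations are known for other critical equations, for instance the heat equation in dimension $d\geq7$ \cite{dPMW} and equivariant wave maps \cite{JK,HK}.

There are two obstacles, and both can be read from the formal equations for the parameters. For $j\geq2$ they are
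\begin{equation}\label{formal}
\begin{aligned}
M\la_j\dot\la_j&=B\,(\la_j/\la_{j-1})^\ka\sin(\theta_j-\theta_{j-1}),\\
M\la_j^2\dot\theta_j&=\ka B\,(\la_j/\la_{j-1})^\ka\cos(\theta_j-\theta_{j-1}),
\end{aligned}
\end{equation}
where $M=\int|Q|^2$, $B>0$, and $\ka=\frac{d-2}2$ if $Q=W$. The first obstacle is the dimension. Concentration in infinite time in \eqref{formal} requires $\ka\geq2$, that is $d\geq6$, and for $d=3,4$ the mass of $W$ is infinite. The second is the height. The interactions $(\la_j/\la_{j-1})^\ka$ decrease quickly with $j$, so that the error produced by the outer bubbles can exceed the force acting on the inner ones.

We remove both obstacles by changing the bubble. Write $x=(x_1,x_2,z)$ with $x_1+ix_2=\rho e^{i\varphi}$ and $z\in\R^{d-2}$, and consider functions of the form
\begin{equation}\label{class}
u(x)=e^{im\varphi}a(\rho,|z|),
\end{equation}
which we call \emph{equivariant}. This class is preserved by the flow and contains a stationary vortex ring $Q$, for which \eqref{formal} holds with $\ka=m+\frac{d-2}2$. When $m$ is large compared with $J$, we have $\ka>2$ and all the interactions have nearly the same size $1/t$. This leads to our main result.

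\begin{theorem}\label{t:main}
Let $d\geq3$, $J\geq2$ and $m\geq5dJ$ be integers, and set
\begin{equation}\label{alpha}
\ka=m+\frac{d-2}2,\qquad \alpha_j=\frac12\Big[\Big(\frac\ka{\ka-2}\Big)^{j-1}-1\Big],\quad j=1,\dots,J.
\end{equation}
There exist a nonzero stationary solution $Q\in H^2(\R^d)$ of the form \eqref{class}, positive constants $c_1=1,c_2,\dots,c_J,T_0,C$, and a solution $u\in C([T_0,\infty),H^1(\R^d))$ of \eqref{nls} such that
\begin{equation}\label{main}
\Big\|u(t)-\sum_{j=1}^J(-i)^{j-1}Q_{c_jt^{-\alpha_j}}\Big\|_{H^1}\leq Ct^{-\alpha_2/4},\qquad t\geq T_0 .
\end{equation}
\end{theorem}

Since $0=\alpha_1<\alpha_2<\dots<\alpha_J$, this is a bubble tower of height $J$, with energy $JE(Q)$. In particular, the quintic NLS in $\R^3$ has towers of every height. The constants $c_j$ are given in \eqref{cj}.

Let us describe the proof. Equivariant stationary states correspond to solutions of a subcritical equation on the hyperbolic space $\HH^{d-1}$, studied by Mancini and Sandeep \cite{MS}. We prove that its ground state is nondegenerate by adapting an oscillation argument from \cite{CGNT}. We then write $u=U+\ve$, with $U$ a modulated sum of bubbles, and solve \eqref{nls} backwards from a large time. The central estimate is
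\[
\|\nabla\ve(t)\|_{L^2}^2\leq t^{-1-1/d},
\]
whose right hand side is smaller than the weakest interaction. It follows from the almost monotonicity of
\[
E(u)-E(U)-\frac1t\sum_{j=2}^J(\alpha_j-\alpha_{j-1})\mathcal V_j ,
\]
where $\mathcal V_j$ is a virial functional of $\ve$, localized at a radius between $\la_j$ and $\la_{j-1}$. Each $\mathcal V_j$ sees all the bubbles inside its radius. Its coefficient is therefore the increment $\alpha_j-\alpha_{j-1}$, which has the sign that we need.

The general scheme is that of \cite{J}. The backward construction goes back to \cite{Me}, the topological treatment of the unstable modes to \cite{CMM}, and the mixed energy--virial functional to \cite{RS}. The analogy between a high equivariance class and a high dimension is familiar from geometric equations, see for instance \cite{GNT}.

We point out some questions that the theorem does not answer. Our bubbles are not copies of $W$, and we make no claim about radial solutions or about towers forming in finite time. The condition on $m$ is not optimal, and \eqref{formal} suggests that $\ka>2$ should suffice.

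The paper is organized as follows.

\noindent In Section \ref{s:2} we fix the notation, recall the Cauchy theory and prove two lemmata on the nonlinearity.

\noindent In Section \ref{s:3} we study the vortex ring and its linearized operator.

\noindent In Section \ref{s:4} we estimate the interactions and derive the modulation equations.

\noindent In Section \ref{s:5} we prove the a priori bound on the remainder.

\noindent In Section \ref{s:6} we choose the final data and prove Theorem \ref{t:main}.

\section{Notation and preliminaries}\label{s:2}

\subsection{Exponents and function spaces}
The integers $d,J,m$ are fixed as in Theorem \ref{t:main}, and all constants may depend on them. We set
\[
s=\frac{d-2}2,\quad \sigma=\min\{1,p-1\},\quad \gamma=\frac1{2d},\quad \beta=\frac12+\gamma,\quad \delta=\frac{\alpha_2}2 .
\]
Then $s(p-1)=2$ and $4\gamma<\sigma$. From \eqref{alpha} we get $1+2\alpha_J\leq e^{2/(5d)}\leq1+\gamma$, and therefore
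\begin{equation}\label{exps}
4\delta\leq2\alpha_J\leq\gamma,\qquad \alpha_j-\alpha_{j-1}=\frac{1+2\alpha_j}\ka\geq2\delta\quad(j\geq2).
\end{equation}

We identify $\mathbb C$ with $\R^2$, so that $a\cdot b=\operatorname{Re}(\bar ab)$ and $f'(a)$ is a symmetric real linear map. We write $\ip gh=\int g\cdot h$ and $\La=s+x\cdot\nabla$. The norm of $L^r$ is $\|\cdot\|_r$, and
\[
\|h\|=\|\nabla h\|_2,\qquad \|h\|_*=\|h\|_{\frac{2d}{d+2}}.
\]
By Sobolev's inequality, $\|h\|_{p+1}\lesssim\|h\|$ and $|\ip gh|\lesssim\|g\|_*\|h\|$. The space of equivariant functions in $\dot H^1$ is denoted by $\EE$.

\subsection{The Cauchy problem}
We use the following results \cite{CW,KT,TV}. Each $u_0\in H^1$ generates a unique maximal solution, continuous in $H^1$, such that $u$ and $\nabla u$ belong locally in time to all Strichartz spaces, including $L^2_tL^{p+1}_x$. It conserves mass and energy and depends continuously on $u_0$. Moreover, there is an admissible pair $(a,b)$ with $a<\infty$ such that, if $\|\nabla e^{it\Delta}u_0\|_{L^a([-\tau,\tau],L^b)}$ is below a fixed threshold, the solution exists on $[-\tau,\tau]$ and these Strichartz norms are $\lesssim\|u_0\|_{H^1}$.

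The norm of the free evolution tends to zero with $\tau$, uniformly on compact subsets of $\dot H^1$. Hence there is $\eta_0>0$ with the following property.

\begin{enumerate}
\item[(C)] For every compact $K\subset\dot H^1$ there is $\tau>0$ such that the above existence statement and bounds hold for all $u_0\in H^1$ at $\dot H^1$-distance at most $\eta_0$ from $K$.
\end{enumerate}

\subsection{Technical lemmata}
In this subsection $U\in H^2$ with $\|U\|\lesssim1$, and $h\in H^1$ with $\|h\|\leq1$. We put
\begin{equation}\label{NG}
\begin{aligned}
N&=f(U+h)-f(U)-f'(U)h,\\
G&=F(U+h)-F(U)-f(U)\cdot h.
\end{aligned}
\end{equation}

\begin{lemma}\label{l:taylor}
\begin{enumerate}[i)]
\item $\|N\|_*\lesssim\|h\|^{1+\sigma}$.
\item If $|D|\lesssim|U|$, then $|\ip DN|\lesssim\|D\|_{p+1}^\sigma\|h\|^2$.
\item Each of the functions $2G$, $h\cdot(f(U+h)-f(U))$ and $s\,U\cdot N$ differs from $f'(U)h\cdot h$ by $O(\|h\|^{2+\sigma})$ in $L^1$.
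\end{enumerate}
\end{lemma}

\begin{proof}
We have $|N|\lesssim|U|^{p-2}|h|^2$ where $|h|\leq|U|/2$, and $|N|\lesssim|h|^p$ elsewhere. H\"older's inequality gives i), and also ii) if $p\geq2$. If $p<2$, in both regions $|D||N|\lesssim|D|^{p-1}|h|^2$, which gives ii).

By homogeneity, $F'''(U)(U,h,h)=(p-1)f'(U)h\cdot h$. Since $s(p-1)=2$, the three functions in iii) have the same quadratic part $f'(U)h\cdot h$. The remainders are $O(|U|^{p-2}|h|^3)$ in the first region and $O(|h|^{p+1})$ in the second.
\end{proof}

For $R>0$ let $\chi_R=(1+|x|^2/R^2)^{-1/2}$, and let $\chi_\infty=1$. The function $w_R=R^2/\chi_R$ has gradient $\chi_Rx$. We define the skew-symmetric operator
\[
A_Rh=\chi_R\,x\cdot\nabla h+\tfrac12(\Delta w_R)h .
\]
Since $0\leq\Delta w_R\leq d\chi_R$, Hardy's inequality gives $\|A_Rh\|_2\lesssim R\|h\|$. Integration by parts yields
\begin{equation}\label{morawetz}
\ip{A_Rh}{\Delta h}=-\int\sum_{k,l}\partial_{kl}w_R\,\partial_kh\cdot\partial_lh+\frac14\int\Delta^2w_R\,|h|^2,
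\end{equation}
and we use this formula as a definition when $h$ is only in $H^1$.

\begin{lemma}\label{l:virial}
If also $\nabla h\in L^{p+1}$, then, uniformly in $R$,
\begin{multline*}
\ip{A_Rh}{\Delta h+f(U+h)-f(U)}\\
\leq-\int\chi_R^3|\nabla h|^2+\ip{\chi_Rf'(U)h}h-\ip{\chi_R\La U}N+C\|h\|^{2+\sigma}.
\end{multline*}
\end{lemma}

\begin{proof}
The Hessian of $w_R$ is at least $\chi_R^3$ times the identity, and
\[
R^2\Delta^2w_R=-(d-1)(d-3)\chi_R^3-6(d-3)\chi_R^5-15\chi_R^7\leq0 .
\]
So \eqref{morawetz} is at most $-\int\chi_R^3|\nabla h|^2$. Next, $\partial_kG=(f(U+h)-f(U))\cdot\partial_kh+N\cdot\partial_kU$. Integrating by parts,
\begin{multline*}
\ip{A_Rh}{f(U+h)-f(U)}\\
=\int\Delta w_R\Big(\frac12h\cdot(f(U+h)-f(U))-G\Big)-\ip{\chi_R(\La U-sU)}N .
\end{multline*}
We conclude by Lemma \ref{l:taylor}-iii).
\end{proof}

\section{The stationary problem}\label{s:3}

Let $n=d-1$, and let $\HH^n$ be the half-space $\{(\rho,z):\rho>0\}$ with the metric $\rho^{-2}(d\rho^2+dz^2)$. If $u=e^{im\varphi}\rho^{-s}v(\rho,z)$, a direct computation gives
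\begin{equation}\label{conformal}
-\Delta u=e^{im\varphi}\rho^{-s-2}(-\Delta_\HH+\omega)v,\qquad \omega=m^2-s^2>0 .
\end{equation}
Functions vanishing near $\{\rho=0\}$ are dense in $\dot H^1$. Thus the map $v\mapsto u$ identifies the functions of $H^1(\HH^n)$ that are radial in $z$ with $\EE$, and
\[
\|u\|^2=2\pi\int_{\HH^n}\big(|\nabla_\HH v|^2+\omega|v|^2\big),\qquad \int|u|^{p+1}=2\pi\int_{\HH^n}|v|^{p+1}.
\]

The exponent $p$ is subcritical in dimension $n$. By \cite{MS}, the infimum over $H^1(\HH^n)$ of $\int(|\nabla_\HH v|^2+\omega v^2)/\|v\|_{L^{p+1}}^2$ is attained by a positive function of the distance $r$ from a point, which tends to zero at infinity and satisfies $v'(r)<0$ for $r>0$. We take this point to be $(1,0)$, so that $2\rho\cosh r=1+|x|^2$, and normalize $v$ by
\begin{equation}\label{ode}
v''+(n-1)\coth r\,v'=\omega v-v^p .
\end{equation}
The vortex ring is $Q=e^{im\varphi}\rho^{-s}v(r)\in\EE$. By \eqref{conformal} and density, $\Delta Q+f(Q)=0$ in $\R^d$.

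\begin{proposition}\label{p:Q}
There is $v_\infty>0$ such that, on $\R^d$,
\begin{gather}
|Q|\simeq\rho^m(1+|x|^2)^{-\ka},\qquad |\La Q|+|\La^2Q|\lesssim|Q|,\label{Qsize}\\
Q(x)=v_\infty(x_1+ix_2)^m+O(|x|^{m+1}).\label{Qjet}
\end{gather}
The functions $Q$ and $\La Q$ belong to $H^2\cap L^{2d/(d+2)}$.
\end{proposition}

\begin{proof}
Regard \eqref{ode} as a linear equation with potential $v^{p-1}$. Its limit at infinity has characteristic roots $-\ka$ and $m-s>0$, so $v=O(e^{-\ka'r})$ for all $\ka'<\ka$. Since $(p-1)\ka>2$, the coefficients converge at the rate $e^{-2r}$. Asymptotic integration then gives $v=v_\infty e^{-\ka r}(1+O(e^{-2r}))$ with $v_\infty>0$, and $|v'|+|v''|\lesssim v$. As $2\cosh r=(1+|x|^2)/\rho$, this proves \eqref{Qjet} and the first part of \eqref{Qsize}.

The operator $\La$ acts on $v$ as $x\cdot\nabla$, and $x\cdot\nabla\log\cosh r=(|x|^2-1)/(|x|^2+1)$. As a function of $\log\cosh r$, $v$ is smooth and its first two derivatives are $O(v)$. This proves the second part of \eqref{Qsize}. The last assertion follows from \eqref{Qsize} and the equations $\Delta Q=-f(Q)$, $\Delta\La Q=-f'(Q)\La Q$.
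\end{proof}

We set $M=\|Q\|_2^2$ and $B=v_\infty\int|Q|^p\rho^m\,dx$, and note that $\ip{\La Q}Q=-M$. The constants in Theorem \ref{t:main} are defined by
\begin{equation}\label{cj}
c_1=1,\qquad \alpha_jMc_j^2=B(c_j/c_{j-1})^\ka\quad(j\geq2).
\end{equation}

We turn to the linearized operator $L=-\Delta-f'(Q)$. Call an equivariant function \emph{real} if its amplitude $a$ in \eqref{class} is real. For real $h_1,h_2$,
\[
L(h_1+ih_2)=L_+h_1+iL_-h_2,\qquad L_+=-\Delta-pV,\quad L_-=-\Delta-V,
\]
where $V=|Q|^{p-1}$.

\begin{proposition}\label{p:nondeg}
The form $\ip{Lh}h$ on $\EE$ has Morse index one, and its kernel is spanned by $iQ$ and $\La Q$. Moreover $L_-\geq0$.
\end{proposition}

\begin{proof}
By \eqref{conformal}, the forms of $L_-$ and $L_+$ correspond to those of $\mathcal L_-=-\Delta_\HH+\omega-v^{p-1}$ and $\mathcal L_+=-\Delta_\HH+\omega-pv^{p-1}$, whose essential spectrum is $[m^2,\infty)$. Since $\mathcal L_-v=0$ and $v>0$, the operator $\mathcal L_-$ is nonnegative with kernel $\R v$. Since $v$ is a constrained minimizer and $\mathcal L_+v=-(p-1)v^p$, the operator $\mathcal L_+$ has exactly one negative eigenvalue, with a radial eigenfunction.

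We expand in spherical harmonics about $(1,0)$. In degree one, $v'$ is a zero mode of constant sign, hence the simple ground state. In higher degrees $\mathcal L_+$ is therefore positive. The zero modes of degree one that are radial in $z$ form a line, which corresponds to $\R\La Q$.

It remains to exclude a zero mode $\psi=\psi(r)$. It would be the second radial eigenfunction, so it would change sign at exactly one radius $r_0$. From \eqref{ode} one computes, with $\omega_1=2m^2-\frac12$,
\begin{gather*}
\mathcal L_+\Big(\sinh r\,v'+\frac{n-2}2\cosh r\,v\Big)=k(r)v^p,\\
k(r)=\cosh r\,\big(s^{-1}-\omega_1v^{1-p}\big).
\end{gather*}
The function on which $\mathcal L_+$ acts is in $H^2(\HH^n)$, because $m>1$. Thus $\psi$ is orthogonal to $v^p$ and to $kv^p$, and $\int(k-k(r_0))v^p\psi=0$. This is impossible if $k$ is strictly decreasing. Now
\[
s\,v^pk'=\sinh r\,(v^p-s\omega_1v)-2\omega_1\cosh r\,|v'| ,
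\]
which is negative where $v^{p-1}\leq s\omega_1$. At any other $r>0$ we have $v^{p-1}>s\omega_1\geq\omega$, so $v^p-\omega v$ is positive and decreasing on $(0,r]$. Integrating \eqref{ode},
\[
|v'(r)|\geq(v^p-\omega v)(r)\,\frac{\int_0^r\sinh^{n-1}r'\,dr'}{\sinh^{n-1}r}\geq(v^p-\omega v)(r)\,\frac{\tanh r}n .
\]
Hence $s\,v^pk'\leq\sinh r\,(v^p-\omega v)(1-2\omega_1/n)<0$.
\end{proof}

The unstable modes are obtained as for $W$ in \cite{DM}.

\begin{proposition}\label{p:coer}
There are $\nu>0$ and $Y^\pm\in\EE$, bounded and rapidly decreasing together with their gradients, such that
\begin{equation}\label{Y}
LY^\pm=\mp i\nu Y^\pm,\qquad \ip{iY^+}{Y^-}\neq0 .
\end{equation}
Moreover, there are $c_0\in(0,1)$ and $C_0>0$ such that, for all $h\in\EE$,
\begin{equation}\label{coer}
\ip{Lh}h\geq c_0\|h\|^2-C_0\Pi(h),
\end{equation}
where $\Pi(h)=\ip Qh^2+\ip{i\La Q}h^2+\ip{iY^+}h^2+\ip{iY^-}h^2$.
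\end{proposition}

\begin{proof}
On real equivariant functions of $L^2$, consider
\[
P=L_-^{1/2}L_+L_-^{1/2}=L_-^2-(p-1)L_-^{1/2}VL_-^{1/2},
\]
defined as a form on $H^2$. It is a form-compact perturbation of $L_-^2$, so its negative spectrum is discrete. The function $h=Q+\La Q$ is orthogonal in $L^2$ to $\ker L_-=\R Q$, and $\ip{L_+h}h=\ip{L_+Q}Q<0$. By the spectral theorem, $h$ is an $H^1$-limit of elements of $L_-^{1/2}H^2$. Thus $P$ has an eigenvalue $-\nu^2<0$, with eigenfunction $g\in H^2$.

Put $g_1=L_-^{1/2}g$ and $g_2=-\nu^{-1}L_+g_1$. The eigenvalue equation reads $L_-^{1/2}g_2=\nu g$, so $g_2\in H^2$ and $L_-g_2=\nu g_1$. Then $Y^\pm=g_1\mp ig_2$ satisfy \eqref{Y}, because $\ip{LY^+}{Y^-}=-2\nu^2\|g\|_2^2$. Boundedness and decay follow by iterating $Y^\pm=(-\Delta\pm i\nu)^{-1}f'(Q)Y^\pm$, since the resolvent kernel decays exponentially and $|f'(Q)|\lesssim(1+|x|)^{-2}$.

We have $\ip{LY^\pm}{Y^\pm}=0$, so the form of $L$ has signature $(1,1)$ on the span of $Y^\pm$. By Proposition \ref{p:nondeg} it is nonnegative on the $L$-orthogonal complement $\{\ip{iY^\pm}h=0\}$, where it vanishes only on $\R iQ+\R\La Q$. Since $\ip{\La Q}Q\neq0$, the form is positive definite on $\{\Pi=0\}$. It is a compact perturbation of $\|h\|^2$, hence coercive on this subspace, and \eqref{coer} follows.
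\end{proof}

\section{The modulated problem}\label{s:4}

Given scales $\la_1>\dots>\la_J>0$ and phases $\theta_1,\dots,\theta_J$, we write $X_j=e^{i\theta_j}X_{\la_j}$ for a profile $X$. The letter $Z$ stands for either $iQ$ or $\La Q$. We set
\[
U=\sum_{j=1}^JQ_j,\qquad \Psi=\Delta U+f(U)=f(U)-\sum_{j=1}^Jf(Q_j).
\]
For $2\leq j\leq J$ let $\mu_j=\la_j/\la_{j-1}$, $I_j=\mu_j^\ka$ and $\tau_j=\theta_j-\theta_{j-1}$. These quantities are set to zero for $j=1$ and $j=J+1$. Finally, $I=\max_jI_j$.

\subsection{Sums of bubbles}

\begin{lemma}\label{l:inter}
Assume that $\la_1\leq2$, that $I$ is small, and that $|\cos\tau_j|\leq1/2$ for $2\leq j\leq J$. Then $|Z_j|\lesssim|U|$ and
\begin{gather}
\int|Q_j||Q_k|\lesssim I\quad(j\neq k),\qquad \Big\|f'(U)-\sum_kf'(Q_k)\Big\|_{d/2}\lesssim I^{\sigma/3},\label{int1}\\
\|\Psi\|_*+\la_J\|\Psi\|_2+\|(f'(U)-f'(Q_j))Z_j\|_*\lesssim I^{\frac12+2\gamma},\label{int2}\\
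\|(f'(U)-f'(Q_j))Y_j^\pm\|_*\lesssim I^{\frac1{2\ka}}.\label{int3}
\end{gather}
Moreover, up to errors $O(\mu_jI_j+I_{j+1}+I^{1+2\gamma})$,
\begin{equation}\label{int4}
\ip\Psi{iQ_j}=-BI_j\sin\tau_j,\qquad \ip\Psi{\La Q_j}=-\ka BI_j\cos\tau_j .
\end{equation}
\end{lemma}

\begin{proof}
Let $e_j=\min\{|x|/\la_j,\la_j/|x|\}^\ka$. By \eqref{Qsize},
\begin{equation}\label{ej}
|Q_j|\simeq|x|^{-s}(\rho/|x|)^me_j,\qquad e_je_k\leq(\la_k/\la_j)^\ka\leq I\quad(j<k).
\end{equation}
At each point, all the bubbles except at most two consecutive ones are $O(I)$ times the largest. The assumption on $\tau_j$ prevents these two from cancelling. Hence $|U|\simeq\max_k|Q_k|\gtrsim|Z_j|$. The first bound in \eqref{int1} follows from $e_je_k\leq I\min\{1,\la_1/|x|\}^{2\ka}$.

Let $q(x)$ and $\tilde q(x)$ be the largest and the second largest of the numbers $|Q_k(x)|$. For $0<a<b$, \eqref{ej} gives
\begin{equation}\label{qq}
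q^b\tilde q^a\lesssim I^a|x|^{-s(a+b)}\sum_ke_k^{b-a}.
\end{equation}
Notice that $\||x|^{-d/r}e_k^c\|_r\lesssim1$ for $c>0$, and that $\||x|^{-s-2}e_k^c\|_2\lesssim\la_k^{-1}$ if $\ka c>1$. Expanding $f$ about the largest bubble, we find
\begin{align*}
\Big|f'(U)-\sum_kf'(Q_k)\Big|&\lesssim q^{p-1-\sigma}\tilde q^\sigma,\\
|\Psi|+|Q_j|\,|f'(U)-f'(Q_j)|&\lesssim q^{p-1}\tilde q,\\
|Q_j|\,|\Psi-f'(Q_j)(U-Q_j)|&\lesssim q^{p-\sigma}\tilde q^{1+\sigma}.
\end{align*}
Since $\tilde q\leq q$, we may apply \eqref{qq} to these three lines with $a=\sigma/3$, $a=\frac12+2\gamma$ and $a=1+2\gamma$ respectively. In the last two cases $b-a=p-1-4\gamma>2/d>1/\ka$. This completes the proof of \eqref{int1} and \eqref{int2}, and shows that
\begin{equation}\label{proj}
\ip\Psi{Z_j}=\sum_{k\neq j}\ip{f'(Q_j)Z_j}{Q_k}+O(I^{1+2\gamma}).
\end{equation}
Bound \eqref{int3} follows in the same way from $|f'(U)-f'(Q_j)|\lesssim|x|^{-2}\sum_{k\neq j}e_k^\sigma$ and $|Y_j^\pm|\lesssim|x|^{-s}e_j^{1/(2\ka)}$.

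By \eqref{ej}, the terms of \eqref{proj} with $k>j$ are $O(I_{j+1})$, and those with $k<j-1$ are $O(I^2)$. For $k=j-1$ we rescale by $\la_j$ and use \eqref{Qjet}. With $H=(x_1+ix_2)^m$, and since $|Q|^p|x|^{m+1}$ is integrable,
\[
\ip{f'(Q_j)Z_j}{Q_{j-1}}=v_\infty I_j\ip{f'(Q)Z}{e^{-i\tau_j}H}+O(\mu_jI_j).
\]
We have $f'(Q)iQ=if(Q)$ and $f'(Q)\La Q=(s+2+x\cdot\nabla)f(Q)$. The adjoint of the last operator maps $H$ to $(s+2-d-m)H=-\ka H$, and \eqref{int4} follows.
\end{proof}

Next we extend \eqref{coer} to several bubbles. Put $\Pi_k(h)=\Pi((e^{-i\theta_k}h)_{1/\la_k})$.

\begin{lemma}\label{l:coer}
For every $\eta>0$ there is $\eta'>0$ with the following property. If $I\leq\eta'$, $1\leq j\leq J$ and $\la_j/\eta'\leq R\leq\infty$, then, for all $h\in\EE$,
\[
(1-c_0)\int\chi_R^3|\nabla h|^2-\sum_{k\geq j}\ip{f'(Q_k)h}h+C_0\sum_{k\geq j}\Pi_k(h)\geq-\eta\|h\|^2 .
\]
\end{lemma}

\begin{proof}
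Suppose that the inequality fails along a sequence with $\eta'\to0$, $\|h\|=1$ and $j$ fixed. On a subsequence, $(e^{-i\theta_k}h)_{1/\la_k}\rightharpoonup h^k$ in $\EE$ for each $k\geq j$. The quantities $\ip{f'(Q_k)h}h$ and $\Pi_k(h)$ converge to $\ip{f'(Q)h^k}{h^k}$ and $\Pi(h^k)$.

For fixed $K$, the annuli $\{\la_k/K<|x|<K\la_k\}$, $k\geq j$, are eventually disjoint, and $\chi_R\to1$ on them. Lower semicontinuity, followed by $K\to\infty$, gives $\liminf\int\chi_R^3|\nabla h|^2\geq\sum_{k\geq j}\|h^k\|^2$. By \eqref{coer}, the lower limit of the left hand side of the inequality is nonnegative, which is a contradiction.
\end{proof}

\subsection{The modulation equations}
From now on $t\geq T_0$, where $T_0$ is large depending only on $d,J,m$. Implicit constants and $o(\cdot)$ terms are uniform with respect to $T_0$, to the solution, and to the final time $T$ used below. We write
\[
\la_j=c_jt^{-\alpha_j}e^{\xi_j},\qquad \theta_j=-(j-1)\frac\pi2+\vartheta_j .
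\]
An equivariant $H^1$ solution $u$ is called \emph{trapped} at time $t$ if $u(t)=U+\ve$, where for all $j$
\begin{gather}
\ip{Q_j}\ve=\ip{i\La Q_j}\ve=0,\label{orth}\\
\|\ve\|\leq t^{-\beta},\quad |a_j^\pm|\leq t^{-\beta-\delta/2},\quad |\xi_j|\leq2^jt^{-\delta},\quad |\vartheta_j|\leq t^{-\delta}.\label{boot}
\end{gather}
Here $a_j^\pm=\la_j^{-2}\ip{iY_j^\pm}\ve$, so that $\Pi_j(\ve)=(a_j^+)^2+(a_j^-)^2$. On an interval we also require the parameters to be continuous. At a trapped time Lemma \ref{l:inter} applies, and by \eqref{exps}
\begin{equation}\label{sizes}
t^{-\gamma}\lesssim\la_j^2\lesssim1,\qquad \mu_j\lesssim t^{-2\delta},\qquad I_j\lesssim\la_j^2/t .
\end{equation}

\begin{proposition}\label{p:mod}
Let $u$ be trapped at time $t$. Then \eqref{orth} determines the parameters near $t$ as $C^1$ functions of time, which depend continuously on $u$. With the convention $\xi_0=\vartheta_0=0$, at time $t$ we have
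\begin{align}
t\dot\xi_j&=-\alpha_j\big((\ka-2)\xi_j-\ka\xi_{j-1}\big)+O(t^{-2\delta}),\label{xi}\\
t\dot\vartheta_j&=\ka\alpha_j(\vartheta_j-\vartheta_{j-1})+O(t^{-2\delta}),\label{theta}\\
\la_j^2\dot a_j^\pm&=\pm\nu a_j^\pm+O(t^{-\beta-\delta}).\label{a}
\end{align}
Moreover, if $N$ is given by \eqref{NG} with $h=\ve$,
\begin{equation}\label{dH}
\frac d{dt}\big(E(u)-E(U)\big)=-\frac1t\sum_j\alpha_j\ip{\La Q_j}N+o(t^{-1-2\beta}).
\end{equation}
\end{proposition}

\begin{proof}
Conditions \eqref{orth} read $\la_j^{-2}\ip{iZ_j}{u-U}=0$. By \eqref{int1} and \eqref{sizes}, their Jacobian with respect to $(\log\la_k,\theta_k)_k$ is a fixed invertible matrix plus $O(t^{\gamma-1}+\|\ve\|)$. Since $u\in C_tH^1\cap C^1_tH^{-1}$, the implicit function theorem gives the first assertion.

Put $b_j=-\dot\la_j/\la_j$ and $\Theta=\max_j(|b_j|+|\dot\theta_j|)$. Then $\dot U=\sum_j(\dot\theta_j\,iQ_j+b_j\La Q_j)$ and
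\begin{equation}\label{eps}
\dot\ve=i\big(\Delta\ve+f'(U)\ve+N+\Psi\big)-\dot U .
\end{equation}
We differentiate $\ip{iZ_j}\ve=0$, using $\Delta Z_j+f'(Q_j)Z_j=0$, bound \eqref{int2} and $\|\dot Z_j\|_*\lesssim\la_j^2\Theta$. This gives
\begin{equation}\label{modid}
\ip{iZ_j}{\dot U}=\ip{Z_j}{\Psi+N}+O\big(t^{-1-3\gamma}+\la_j^2\Theta t^{-\beta}\big).
\end{equation}
By \eqref{int1}, up to $O(\Theta/t)$ the left hand side is $M\la_j^2b_j$ for $Z=iQ$, and $-M\la_j^2\dot\theta_j$ for $Z=\La Q$. By Lemma \ref{l:taylor}-ii), $\ip{Z_j}N=O(t^{-1-2\gamma})$. We divide by $\la_j^2$ and apply \eqref{int4} and \eqref{sizes}, noting that $I_{j+1}/\la_j^2\lesssim\mu_{j+1}^2/t$. We obtain first $\Theta\lesssim1/t$, and then
\[
b_j=-\frac{BI_j}{M\la_j^2}\sin\tau_j+O(t^{-1-2\delta}),\qquad
\dot\theta_j=\frac{\ka BI_j}{M\la_j^2}\cos\tau_j+O(t^{-1-2\delta}).
\]
By \eqref{exps} and \eqref{cj},
\[
\frac{BI_j}{M\la_j^2}=\frac{\alpha_j}t\,e^{(\ka-2)\xi_j-\ka\xi_{j-1}}.
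\]
Also $b_j=\alpha_j/t-\dot\xi_j$, and $\tau_j=-\frac\pi2+\vartheta_j-\vartheta_{j-1}$ for $j\geq2$. Linearizing, we get \eqref{xi} and \eqref{theta}.

For \eqref{a} we pair \eqref{eps} with $iY_j^\pm$. By \eqref{Y}, the term $i(\Delta+f'(Q_j))\ve$ contributes $\pm\nu a_j^\pm$. By \eqref{int3}, replacing $f'(Q_j)$ with $f'(U)$ costs $O(t^{-\beta-\delta})$. The terms $N$, $\Psi$ and $\dot U$ contribute $O(t^{-\beta(1+\sigma)})$, $O(t^{-\beta-\gamma})$ and $O(t^{-1})$. The time derivative of $\la_j^{-2}Y_j^\pm$ contributes $O(t^{-1-\beta})$. All of these are $O(t^{-\beta-\delta})$.

Finally, conservation of energy gives $\frac d{dt}(E(u)-E(U))=\ip\Psi{\dot U}$. We multiply \eqref{modid} by $\dot\theta_j$ when $Z=iQ$ and by $b_j$ when $Z=\La Q$, and sum. The left hand sides add up to $\ip{i\dot U}{\dot U}=0$, so
\[
\ip\Psi{\dot U}=-\ip{\dot U}N+O(t^{-2-3\gamma}).
\]
Since $b_j-\alpha_j/t$ and $\dot\theta_j$ are $O(t^{-1-\delta})$, Lemma \ref{l:taylor}-ii) yields \eqref{dH}.
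\end{proof}

\section{A priori estimates on the remainder}\label{s:5}

In this section we improve the bounds \eqref{boot}, except for those on $\xi_2,\dots,\xi_J$ and on the $a_j^-$.

\begin{proposition}\label{p:apriori}
Let $u$ be trapped on $[T_1,T]\subset[T_0,\infty)$. Assume that
\begin{equation}\label{final}
\xi_1(T)=\vartheta_j(T)=a_j^+(T)=0\ \text{ for all }j,\qquad \|\ve(T)\|_{H^1}\lesssim T^{-\beta-\delta/2}.
\end{equation}
Then, on $[T_1,T]$,
\begin{gather}
|\xi_1|+|\vartheta_j|\lesssim t^{-2\delta},\qquad |a_j^+|\lesssim t^{-\beta-\delta},\qquad \|\ve\|_2^2\lesssim t^{-\delta},\label{imp1}\\
\|\ve\|^2=o(t^{-2\beta}).\label{imp2}
\end{gather}
\end{proposition}

\begin{proof}
We begin with \eqref{imp1}. Since $\alpha_1=0$, the bounds on $\xi_1$ and $\vartheta_1$ follow by integrating \eqref{xi} and \eqref{theta} backwards from $T$. If $\vartheta_{j-1}=O(t^{-2\delta})$, then $\frac d{dt}(t^{-\ka\alpha_j}\vartheta_j)=O(t^{-\ka\alpha_j-1-2\delta})$, and the same bound follows for $\vartheta_j$. From \eqref{a},
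\[
|a_j^+(t)|\lesssim t^{-\beta-\delta}\int_t^T\la_j^{-2}(t')\exp\Big(-\nu\int_t^{t'}\la_j^{-2}\Big)dt'\lesssim t^{-\beta-\delta}.
\]
By \eqref{orth}, $\|u\|_2^2=\|U\|_2^2+\|\ve\|_2^2$, while $\|U\|_2^2=M+O(t^{-\delta})$. Conservation of mass gives the bound on $\|\ve\|_2$.

To prove \eqref{imp2} we introduce, for $2\leq j\leq J$,
\[
R_j(t)=t^{-(\alpha_j+\alpha_{j-1})/2},\qquad
\mathcal V_j=\frac12\ip{iA_{R_j}\ve}\ve=\frac12\ip{i\chi_{R_j}x\cdot\nabla\ve}\ve .
\]
We have $\la_j/R_j+R_j/\la_{j-1}\lesssim t^{-\delta}$ and $|\mathcal V_j|\leq\|\ve\|_2\|\ve\|\lesssim t^{-\beta}$. We claim that, for almost every $t$,
\begin{equation}\label{dV}
\dot{\mathcal V}_j\leq-\sum_{k\geq j}\ip{\La Q_k}N+o(t^{-2\beta}).
\end{equation}

Indeed $|\partial_t(\chi_{R_j}x)|\leq|\dot R_j|\lesssim1/t$ and $\|\dot U\|_2\lesssim1/t$, so \eqref{eps} gives
\[
\dot{\mathcal V}_j=\ip{A_{R_j}\ve}{\Delta\ve+f(U+\ve)-f(U)}+\ip{A_{R_j}\ve}\Psi+O(t^{-1-\beta}).
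\]
This formula, and the absolute continuity of $\mathcal V_j$, are justified by mollifying $\ve$ in space. Every term passes to the limit in $L^1(T_1,T)$, by \eqref{morawetz} and because $\nabla\ve\in L^2_tL^{p+1}_x$. By \eqref{int2} and \eqref{sizes},
\[
|\ip{A_{R_j}\ve}\Psi|\lesssim\|\ve\|\,\|\Psi\|_2\lesssim t^{-2\beta-\gamma/2}.
\]
To the first term we apply Lemma \ref{l:virial}. Dominated convergence and \eqref{int1} give
\[
\Big\|\chi_{R_j}\La U-\sum_{k\geq j}\La Q_k\Big\|_{p+1}+\Big\|\chi_{R_j}f'(U)-\sum_{k\geq j}f'(Q_k)\Big\|_{d/2}=o(1).
\]
The first of these two functions is pointwise $O(|U|)$, so Lemma \ref{l:taylor}-ii) applies to it. Therefore
\[
\dot{\mathcal V}_j\leq-\sum_{k\geq j}\ip{\La Q_k}N-\Big[\int\chi_{R_j}^3|\nabla\ve|^2-\sum_{k\geq j}\ip{f'(Q_k)\ve}\ve\Big]+o(t^{-2\beta}).
\]
By Lemma \ref{l:coer} and \eqref{boot}, the bracket is at least $-o(t^{-2\beta})$. This proves \eqref{dV}.

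Now set
\[
\mathcal K=E(u)-E(U)-\frac1t\sum_{j=2}^J(\alpha_j-\alpha_{j-1})\mathcal V_j .
\]
The coefficients $\alpha_j-\alpha_{j-1}$ are positive, and their sum over $2\leq j\leq k$ is $\alpha_k$. When we combine \eqref{dH} and \eqref{dV}, the terms $\ip{\La Q_k}N$ therefore cancel. Since $t^{-2}\mathcal V_j=o(t^{-1-2\beta})$, we are left with
\begin{equation}\label{dK}
\dot{\mathcal K}\geq-o(t^{-1-2\beta}).
\end{equation}

On the other hand, $E(u)-E(U)=-\ip\Psi\ve+\frac12\|\ve\|^2-\int G$. By Lemma \ref{l:taylor}-iii), \eqref{int1} and \eqref{int2},
\[
2\mathcal K=\|\ve\|^2-\sum_k\ip{f'(Q_k)\ve}\ve+o(t^{-2\beta}).
\]
Hence $\mathcal K(T)=o(T^{-2\beta})$ by \eqref{final}. Lemma \ref{l:coer} with $j=1$ and $R=\infty$ gives $c_0\|\ve\|^2\leq2\mathcal K+o(t^{-2\beta})$. Integrating \eqref{dK} over $[t,T]$ we obtain \eqref{imp2}.
\end{proof}

\section{Convergence to a bubble tower}\label{s:6}

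The remaining $2J-1$ quantities are unstable backwards in time. We collect them in the vector
\[
\zeta(t)=\Big((2^{-j}t^\delta\xi_j)_{2\leq j\leq J},\ (t^{\beta+\delta/2}a_j^-)_{1\leq j\leq J}\Big),
\]
which belongs to the cube $\mathcal C=[-1,1]^{2J-1}$ at trapped times, and control them by the choice of the final data.

\begin{proposition}\label{p:shoot}
For every $T>T_0$ there is a solution which satisfies \eqref{final} and is trapped on $[T_0,T]$.
\end{proposition}

\begin{proof}
Given $\zeta^0\in\mathcal C$, we define $u(T)$ as follows. The conditions $\zeta(T)=\zeta^0$ and \eqref{final} prescribe all the numbers $\xi_j,\vartheta_j,a_j^\pm$ at time $T$. Let $X,X'$ range over $\{iQ,\La Q,Y^+,Y^-\}$, and consider the $4J\times4J$ matrix $\la_j^{-2}\ip{iX_j}{X_k'}$. Its diagonal blocks are equal to a fixed matrix. This is invertible because $\ip{\La Q}Q\neq0$, $\ip{iY^+}{Y^-}\neq0$ and, by \eqref{Y}, $\ip{iY^\pm}Z=0$. The other blocks are $o(1)$, because $\|X\|_*<\infty$ and $X'_\la\rightharpoonup0$ in $\dot H^1$ as $\la\to0$ or $\la\to\infty$.

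Thus there is a unique $\ve(T)$ in the span of the $X_k'$ which satisfies \eqref{orth} and has the prescribed $a_j^\pm$. It depends continuously on $\zeta^0$ and obeys the bound in \eqref{final}. We solve \eqref{nls} with $u(T)=U+\ve(T)$. The solution is equivariant by uniqueness.

Let $T_1=T_1(\zeta^0)\geq T_0$ be the infimum of the times $t'$ such that $u$ exists and is trapped on $[t',T]$. The sums $U$ allowed by \eqref{boot} for $t\in[T_0,T]$ form a compact subset of $\dot H^1$. By (C), the solution extends beyond $T_1$, and by Proposition \ref{p:mod} so does its decomposition.

Suppose that $T_1>T_0$ for all $\zeta^0$. Proposition \ref{p:apriori} makes every bound in \eqref{boot} strict, except possibly those on $\zeta$. So $\zeta(T_1)\in\partial\mathcal C$.

We check that the exit is transversal. If $t^\delta|\xi_j|=2^j$ at a trapped time, with $j\geq2$, then \eqref{xi} and $|\xi_{j-1}|\leq2^{j-1}t^{-\delta}$ give
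\[
t\frac d{dt}\big(t^\delta|\xi_j|\big)\leq2^j\Big(\delta-\alpha_j\big(\tfrac\ka2-2\big)\Big)+O(t^{-\delta})<0 .
\]
If $t^{\beta+\delta/2}|a_j^-|=1$, then \eqref{a} gives
\[
\la_j^2\frac d{dt}\big(t^{\beta+\delta/2}|a_j^-|\big)=-\nu+O(t^{-\delta/2})<0 .
\]
So $\zeta$ leaves $\mathcal C$, in the direction of decreasing time, as soon as it reaches the boundary. By continuous dependence, $T_1$ is a continuous function of $\zeta^0$, and $T_1=T$ on $\partial\mathcal C$. The map $\zeta^0\mapsto\zeta(T_1)$ is then a retraction of $\mathcal C$ onto $\partial\mathcal C$, contradicting Brouwer's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $u^{(n)}=U^{(n)}+\ve^{(n)}$ be the solution given by Proposition \ref{p:shoot} for $T=T_0+n$. On each compact interval of $[T_0,\infty)$, the functions $u^{(n)}$ are bounded in $H^1$ and their time derivatives are bounded in $H^{-1}$. By (C), the Strichartz norms of $u^{(n)}$ and $\nabla u^{(n)}$ are bounded as well. By Proposition \ref{p:mod}, the parameters are uniformly Lipschitz.

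Along a subsequence, the parameters converge locally uniformly, and $u^{(n)}(t)\to u(t)$ for every $t$, weakly in $H^1$ and strongly in $L^p_{\rm loc}$. The limit solves \eqref{nls}, and $u,\nabla u$ have locally finite Strichartz norms. Duhamel's formula then shows that $u\in C([T_0,\infty),H^1)$.

By lower semicontinuity, \eqref{boot} and \eqref{imp1} pass to the limit. So $u=U+\ve$, with
\[
\|\ve\|\leq t^{-\beta},\qquad \|\ve\|_2\lesssim t^{-\delta/2},\qquad |\xi_j|+|\vartheta_j|\lesssim t^{-\delta}.
\]
The last bound implies $\|Q_j-(-i)^{j-1}Q_{c_jt^{-\alpha_j}}\|_{H^1}\lesssim t^{-\delta}$. Since $\delta/2=\alpha_2/4$, this proves \eqref{main}.
\end{proof}

\end{document}
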